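\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hunt's hypothesis for subordinators and L\'evy processes via approximate clocks.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct subordinators with no drift and with smooth transition densities for which some semipolar set is not polar. Thus Hunt's hypothesis (H), which is the maximum principle for the renewal density, can fail in the absence of uniform motion, contrary to Getoor's conjecture. The examples come from a series test which applies to every L\'evy process in $\R^d$. It gives a sufficient condition and a necessary condition for (H), and the exponents in both are best possible. On the line, we prove the conjecture under a local regularity condition on the L\'evy measure.
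\end{abstract}

\section{Introduction}

The strong renewal theorem of Garsia and Lamperti \cite{GL} describes the local behaviour of a renewal measure at large distances. Doney \cite{D15}, and Caravenna and Doney \cite{CD}, found exactly when it holds for asymptotically stable renewal processes and subordinators; the answer depends on how the mass of the jump distribution clusters. One of the original uses of such theorems, in Williamson \cite{W}, was to show that a renewal measure has the same potential theory as a Riesz kernel. Here we study the potential theory of renewal measures at small distances, without assuming regular variation. The basic question is then whether Hunt's hypothesis (H) of 1958 holds \cite{Hunt}: is every semipolar set polar? It fails for uniform motion, and Getoor conjectured (see \cite{GR}) that it holds for essentially all L\'evy processes, apart from those with an evident translation component. The natural test case is a subordinator with no drift.

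We show that (H) can fail for such a subordinator, even when its L\'evy tail is within logarithmic factors of a stable one. The cause is again clustering of the jumps. It produces frequencies $\xi$ for which $e^{i\xi X_t}$ turns almost like the hand of a clock. Our main result says that, for an arbitrary L\'evy process in $\R^d$, (H) can fail only if there are accurate clocks at all large speeds, and does fail if they are accurate enough.

\section{Results}

Let $X$ be a L\'evy process in $\R^d$ with L\'evy measure $\Pi$ and exponent $\psi$, so that $E_0e^{i\xi\cdot X_t}=e^{-t\psi(\xi)}$. We write $P_t$ for its semigroup, $U^q$ for its resolvent, and $T_A=\inf\{t>0:X_t\in A\}$. A point $x$ is regular for a nearly Borel set $A$ if $P_x(T_A=0)=1$. A set with no regular points is thin, and a subset of a countable union of thin sets is \emph{semipolar}. The set $A$ is \emph{polar} if $P_x(T_A<\infty)=0$ for all $x$, and \emph{essentially polar} if this holds for almost all $x$. We take Hunt's hypothesis in the form
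\begin{equation}
\text{every semipolar set is essentially polar.}\tag{H}
\end{equation}
When the resolvent is absolutely continuous, which is the classical setting and covers all our examples, essentially polar sets are polar \cite{Ha}. Then (H) has its usual meaning, and is equivalent to the maximum principle for bounded potentials \cite{BG2}. The letters $c,C$ denote positive constants which may vary.

For $j\ge1$ we call $\{\xi:2^j\le|\psi(\xi)|<2^{j+1}\}$ the $j$th \emph{shell}, and put
\[
\eps_j=\inf\left\{\frac{\re\psi(\xi)}{|\psi(\xi)|}:2^j\le|\psi(\xi)|<2^{j+1}\right\},
\]
with $\eps_j=1$ if the shell is empty.

\begin{theorem}\label{test}
Let $X$ be any L\'evy process in $\R^d$.

(i) If $\sum\eps_j=\infty$, then (H) holds.

(ii) If $\sum\sqrt{\eps_j}<\infty$, then (H) fails.
\end{theorem}

\begin{remark}
Kanda \cite{Ka} and Forst \cite{F} proved (H) under the sector condition $|\im\psi|\le C(1+\re\psi)$; see also Silverstein \cite{S}. Rao \cite{R} replaced $C$ by $f(1+\re\psi)$, where $f$ increases and $\int^\infty dx/(xf(x))=\infty$. Further extensions are due to Hu, Sun and Zhang \cite{HSZ,HS2}. Part (i) contains Rao's criterion, and its proof follows the energy method of these papers. The main novelty is the converse (ii). As far as we know, the earlier results on the failure of (H), such as those in \cite{HS}, all rest on a true drift in some direction.
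\end{remark}

Our main application is the following.

\begin{theorem}\label{ex}
(i) Let $\alpha\in(0,1)$ and let $\kappa>2/(1-\alpha)$ be an integer. Then (H) fails for the subordinator with no drift and L\'evy measure
\begin{equation}
\Pi=\sum_{k\ge1}(k!)^{\kappa\alpha}\,\delta_{(k!)^{-\kappa}}.\label{main}
\end{equation}
This process has bounded $C^\infty$ transition densities, and for small $x$
\[
cx^{-\alpha}(\log 1/x)^{-\kappa\alpha}\le\Pi((x,\infty))\le Cx^{-\alpha}.
\]

(ii) Given $0<\alpha_1<\alpha_2<1$, (H) fails for some subordinator with no drift whose L\'evy measure has a smooth density $\pi$ with $x^{-1-\alpha_1}\le\pi(x)\le Cx^{-1-\alpha_2}$ on $(0,1)$.

(iii) (H) fails for some real L\'evy process with unbounded variation and bounded $C^\infty$ transition densities.

(iv) There are two independent subordinators which satisfy (H), and whose sum does not.
\end{theorem}

\begin{remark}
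The simplest case of (i) is $\Pi=\sum k!\,\delta_{(k!)^{-4}}$. The problems of driftless subordinators, of processes with unbounded variation and of sums are discussed in the survey \cite{HS3}, and the class in (ii) is considered in \cite{HSZ}. To our knowledge all four have been open.
\end{remark}

Clustering of the jumps is essential in these examples. For $d=1$, with $\sigma^2$ the Gaussian coefficient, put
\[
V(r)=\sigma^2+\int_{|x|\le r}x^2\,\Pi(dx),\qquad Q(r)=r^{-2}V(r)+\Pi\{|x|>r\}.
\]

\begin{theorem}\label{reg}
Let $d=1$ and assume that
\begin{equation}
\re\psi(1/r)\ge cQ(r)\quad\text{for all small }r>0.\label{R}
\end{equation}
Then (H) fails if and only if $X$ has bounded variation and non-zero drift. Condition (\ref{R}) holds if $\Pi\{|x|>r\}$ is regularly varying at $0$ with negative index. It also holds if $\Pi$ has a density $\pi$ with
\begin{equation}
|x|^3\pi(x)\le CV(|x|),\qquad x\ne0,\label{dens}
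\end{equation}
and so whenever $\pi$ is monotone on each half-line.
\end{theorem}

\begin{remark}
Condition (\ref{dens}) is a small-jump analogue of the bound $xp(x)\le C\overline F(x)$ under which Doney \cite{D97} proved the strong renewal theorem. In contrast with that theorem, regular variation alone is enough here, whatever the negative index.
\end{remark}

For very lacunary subordinators we can give a necessary and sufficient condition, in which the square root appears again.

\begin{theorem}\label{sharp}
Let $b_1=1$ and $0<b_{k+1}\le b_k/2$. Let $a_1>a_2>\cdots$ be powers of $1/2$ which decrease rapidly enough, in the sense that each $a_k$ is below a threshold determined by $(b_i)$ and $a_1,\dots,a_{k-1}$. Then the subordinator with no drift and
\[
\Pi=\sum_{k\ge1}\frac{b_k-b_{k+1}}{a_k}\,\delta_{a_k}
\]
has a renewal density, and it satisfies (H) if and only if $\sum\sqrt{b_{k+1}/b_k}=\infty$. Moreover, for any $p>0$, $\sum(b_{k+1}/b_k)^p<\infty$ implies $\sum\eps_j^p<\infty$.
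\end{theorem}

\begin{remark}
It follows that neither exponent in Theorem \ref{test} can be improved, even for subordinators. If $b_{k+1}/b_k=(k+1)^{-2}$, then (H) holds although $\sum\eps_j^p<\infty$ for all $p>1/2$. On the other hand, take unit drift and L\'evy density $x^{-2}(\log 1/x)^{-1}(\log\log 1/x)^{-2}$ near $0$. Then (H) fails because of the drift. But $|\psi(\xi)|\sim|\xi|$ and $\re\psi(\xi)\ge\xi^2V(1/|\xi|)/3$, so $\eps_j\ge c/(j\log^2j)$ for large $j$, and $\sum\eps_j^p=\infty$ for all $p<1$.

We do not have an explicit necessary and sufficient condition covering all L\'evy processes. These two examples show that no test of the form $\sum\eps_j^p=\infty$ can be one.
\end{remark}

\section{Proof of Theorem \protect\ref{test}}

We use two standard facts. The points of a Borel set which are not regular for it form a semipolar set \cite[II.3.3]{BG}. A nearly Borel set which is not essentially polar has a compact subset with the same property, by Hunt's approximation theorem \cite[Section I.10]{BG}. We write $\hat f(\xi)=\int e^{-i\xi\cdot x}f(x)dx$, so that $P_tf$ has transform $e^{-t\psi}\hat f$.

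The following lemma is essentially due to Kanda and Rao. We give a proof which needs no assumption about densities.

\begin{lemma}\label{energy}
If (H) fails, there is a probability measure $\mu$ on $\R^d$ such that
\[
\mathcal E(q)=\int\re\frac1{q+\psi}\,|\hat\mu|^2d\xi\quad\text{and}\quad W(q)=\int\frac{q}{|q+\psi|^2}\,|\hat\mu|^2d\xi
\]
are bounded for $q\ge1$, and $\liminf_{q\to\infty}W(q)>0$.
\end{lemma}

\begin{proof}
Some thin set $A$ is not essentially polar, and it is the union of the sets $\{x\in A:E_xe^{-T_A}\le1-1/n\}$. So there is a compact $K$, not essentially polar, such that $E_xe^{-T}\le\rho<1$ for $x\in K$, where $T=T_K$. The visits to $K$ therefore occur at times $T=T_1<T_2<\cdots$ with no finite accumulation point. In particular $K$ is Lebesgue null.

For $q\ge1$ put $u_q(x)=E_x\sum_ne^{-qT_n}$, so that
\begin{equation}
u_q(x)\le(1-\rho)^{-1}E_xe^{-qT}.\label{u}
\end{equation}
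If $K'$ is the unit neighbourhood of $K$, then $U^1\mathbf 1_{K'}\ge c$ on $K$. Hence $u_1\le CU^1\mathbf 1_{K'}$, and $c_0:=\int u_1$ lies in $(0,\infty)$. The Markov property gives $u_1=u_q+(q-1)U^qu_1$, so $(q+\psi)\hat u_q$ does not depend on $q$. In particular $\int u_q=c_0/q$.

The functions $f_h=(u_q-e^{-qh}P_hu_q)/h$ are non-negative, and $\hat f_h\to(q+\psi)\hat u_q$ as $h\downarrow0$. By L\'evy's continuity theorem,
\[
(q+\psi)\hat u_q=c_0\hat\mu
\]
for a probability measure $\mu$. By Plancherel's theorem, $W(q)$ is a constant multiple of $q\int u_q^2\le c_0/(1-\rho)$. For $q=1$ we also have
\[
(2\pi)^{-d}\int\re\frac{1-e^{-h(1+\psi)}}h\,|\hat u_1|^2d\xi=\int u_1f_h\le\frac{c_0}{1-\rho},
\]
and Fatou's lemma gives $\mathcal E(1)<\infty$. So $\mathcal E(q)-W(q)=\int\re\psi\,|q+\psi|^{-2}|\hat\mu|^2d\xi$ is bounded, and tends to $0$ by dominated convergence. It remains to bound $\mathcal E(q)$ from below.

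Put $w_h=U^qf_h=h^{-1}\int_0^he^{-qt}P_tu_q\,dt$. Then $w_h\uparrow u_q$ as $h\downarrow0$, and $|\hat w_h|\le|\hat u_q|$. With $Z_h=\int_0^\infty e^{-qt}f_h(X_t)dt$, the invariance of Lebesgue measure gives
\begin{equation}
q\int E_xZ_h^2\,dx=\int f_hw_h=(2\pi)^{-d}\int(q+\re\psi)|\hat w_h|^2d\xi\le C\mathcal E(q).\label{Z}
\end{equation}
For any stopping time $S$ we have $e^{-qS}w_h(X_S)\le E_x(Z_h\mid\mathcal F_S)$, whence
\begin{equation}
E_x\{e^{-2qS}u_q(X_S)^2\}\le\liminf_{h\downarrow0}E_xZ_h^2.\label{Z2}
\end{equation}

Since $K$ is null and the jump times are countable, Fubini's theorem shows that, from almost every $x$, no jump of $X$ lands in $K$. Fix such an $x\notin K$, and let $S_n$ be the entrance time of the open $1/n$-neighbourhood of $K$. Then $S_n\uparrow T$ by quasi-left-continuity. On $\{T<\infty\}$ we have $S_n<T$, because $X$ is continuous at $T$. Therefore
\[
e^{-qS_n}u_q(X_{S_n})\ge E_x(e^{-qT}\mid\mathcal F_{S_n})\to e^{-qT}\quad\text{a.s.}
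\]
From (\ref{Z}), (\ref{Z2}), Fatou's lemma and (\ref{u}) we get
\[
C\mathcal E(q)\ge q\int E_xe^{-2qT}dx\ge q(1-\rho)\int u_{2q}=(1-\rho)c_0/2,
\]
as required.
\end{proof}

\begin{proof}[Proof of (i)]
Suppose that (H) fails, and put $\nu(d\xi)=|\hat\mu|^2d\xi$. Then $\nu(|\psi|\le r)\le4rW(r)\le Cr$ for $r\ge1$. Given an integer $M$, let
\[
D_j=\{\xi:2^{j-M}\le|\psi(\xi)|<2^{j+M}\},\qquad j\ge M.
\]
Since $|q+\psi|\ge\max(q,|\psi|)$, the complement of $D_j$ contributes at most $C2^{-M}$ to $W(2^j)$. So we can fix $M$ such that $\nu(D_j)\ge c2^j$ for all large $j$. If $\eps_j^*$ is the infimum of $\re\psi/|\psi|$ on $D_j$, then
\[
\int_{D_j}\frac{\re\psi}{|1+\psi|^2}\,d\nu\ge c\eps_j^*.
\]
The sets $D_j$ have bounded overlap and $\mathcal E(1)<\infty$, so $\sum\eps_j^*<\infty$.

To pass to $\eps_j$, note that $|1-e^{in\theta}-n(1-e^{i\theta})|\le n(n-1)(1-\cos\theta)$. By the L\'evy--Khintchine formula,
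\[
|\psi(n\xi)-n\psi(\xi)|\le n^2\re\psi(\xi),\qquad n\ge1.
\]
Take $\xi\in D_j$ with $\re\psi(\xi)\le(\eps_j^*+2^{-j})|\psi(\xi)|$. There is an $n\le2^{2M+3}$ such that $n|\psi(\xi)|/2^{j+M+2}\in[5/4,3/2]$. For large $j$ the point $n\xi$ then lies in shell $j+M+2$, and shows that $\eps_{j+M+2}\le C(\eps_j^*+2^{-j})$. Thus $\sum\eps_j<\infty$.
\end{proof}

\begin{proof}[Proof of (ii)]
We construct a set which the path visits at an isolated time. The idea is to start from a tick of a slow clock, move to the nearest tick of a faster clock, and continue indefinitely. The clocks are given independent random phases, a standard device in rounding arguments, so that near ties are unlikely.

For large $j$ choose $\xi$ in the $j$th shell with $\re\psi(\xi)\le(\eps_j+4^{-j})|\psi(\xi)|$. Changing its sign if necessary, we have $2^{j-1}\le-\im\psi(\xi)<2^{j+1}$. Keep every fifth shell and relabel these points $\xi_0,\xi_1,\dots$. Put
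\[
v_n=-\im\psi(\xi_n),\quad\ell_n=2\pi/v_n,\quad\gamma_n=\ell_n\re\psi(\xi_n),\quad\phi_n(x)=\xi_n\cdot x/v_n.
\]
Then $8\le\ell_n/\ell_{n+1}\le128$. By discarding initial terms we can make $\sum\sqrt{\gamma_n}$ as small as we wish.

Let $Z_t=\exp\{iv_n(\phi_n(X_t-X_0)-t)\}$. Then $M_t=e^{t\re\psi(\xi_n)}Z_t$ is a martingale with $E|M_t-1|^2=e^{2t\re\psi(\xi_n)}-1$, and $|Z_t-1|\le|M_t-1|$. Doob's inequality gives
\begin{equation}
E\sup_{t\le4\ell_n}\operatorname{dist}\big(\phi_n(X_t-X_0)-t,\ \ell_n\Z\big)\le C\ell_n\sqrt{\gamma_n},\label{noise}
\end{equation}
with an absolute constant $C$.

\emph{The set.} Let $\omega_n$ be uniform on $[0,\ell_n)$, independent of each other and of $X$, and put
\[
L_n(x)=\omega_n-\phi_n(x)+\ell_n\Z.
\]
Let $s_{-1}(x)=0$, and let $s_n(x)$ be the point of $L_n(x)$ in $s_{n-1}(x)+[-\ell_n/2,\ell_n/2)$. Then $s(x)=\lim s_n(x)$ exists and
\begin{equation}
|s(x)-s_n(x)|\le\ell_{n+1}.\label{s}
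\end{equation}
The Borel set $A=\{x:s(x)=0\}$ depends on $\omega=(\omega_n)$, but not on the path.

\emph{The time of the visit.} Fix any starting point. Put $\tau_{-1}=2\ell_0$, and for $n\ge0$ define
\[
\sigma_n=\tau_{n-1}-2\ell_n,\qquad I_n=[\tau_{n-1}-2\ell_n,\ \tau_{n-1}+2\ell_n],
\]
and let $\tau_n$ be the point of $\sigma_n+L_n(X_{\sigma_n})$ in $\tau_{n-1}+[-\ell_n/2,\ell_n/2)$. Each $I_{n+1}$ lies in the interior of $I_n$, so the intervals shrink to the point $\tau=\lim\tau_n$.

We have $\sigma_0=0$, and for fixed $\omega$ the time $\sigma_{n+1}>\sigma_n$ is $\mathcal F_{\sigma_n}$-measurable. So each $\sigma_n$ is a stopping time. It depends only on $X$ and $\omega_0,\dots,\omega_{n-1}$, and so does
\[
\Delta_n=\sup_{t\in I_n}\operatorname{dist}\big(\phi_n(X_t-X_{\sigma_n})-(t-\sigma_n),\ \ell_n\Z\big).
\]
By (\ref{noise}) and the strong Markov property, $E\Delta_n\le C\ell_n\sqrt{\gamma_n}$. By construction,
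\begin{equation}
\text{for }t\in I_n,\text{ the set }t+L_n(X_t)\text{ has a point within }\Delta_n\text{ of }\tau_n.\label{near}
\end{equation}

For $n\ge1$ let
\[
G_n=\{|\tau_n-\tau_{n-1}|+\Delta_{n-1}+\Delta_n<\ell_n/2\}.
\]
Given $X$ and $\omega_0,\dots,\omega_{n-1}$, the difference $\tau_n-\tau_{n-1}$ is uniform on $[-\ell_n/2,\ell_n/2)$. Hence
\[
P(G_n^c)\le2E(\Delta_{n-1}+\Delta_n)/\ell_n\le C(\sqrt{\gamma_{n-1}}+\sqrt{\gamma_n}).
\]
So we may assume that $G=\bigcap_{n\ge1}G_n$ has probability at least $1/2$, for every starting point.

We claim that on $G$
\begin{equation}
|t+s_n(X_t)-\tau_n|\le\Delta_n\quad\text{for all }n\ge0\text{ and }t\in I_{\max(n,1)}.\label{lock}
\end{equation}
It suffices to check that the point in (\ref{near}) is at distance less than $\ell_n/2$ from $t+s_{n-1}(X_t)$, for then it equals $t+s_n(X_t)$. When $n=0$ the distance is at most $\Delta_0+2\ell_1<5\ell_1/2<\ell_0/2$. When $n\ge1$ it is, by induction, at most $\Delta_n+|\tau_n-\tau_{n-1}|+\Delta_{n-1}<\ell_n/2$.

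Putting $t=\tau$ in (\ref{lock}) and letting $n\to\infty$, we see that $X_\tau\in A$. Conversely, suppose that $n\ge1$, $t\in I_n$ and $X_t\in A$. By (\ref{s}) and (\ref{lock}),
\[
|t-\tau_n|\le\ell_{n+1}+\Delta_n<2\ell_{n+1},
\]
so $t\in I_{n+1}$. Thus on $G$ the interior point $\tau$ is the only time in $I_1$ at which $X$ is in $A$.

\emph{Conclusion.} By Fubini's theorem we can fix $\omega$ so that $P_x(G)>0$ for a set of $x$ of positive measure. For rational $r>0$ let $S_r=\inf\{t>r:X_t\in A\}$. By the strong Markov property, almost surely, whenever $X_{S_r}$ is regular for $A$ the time $S_r$ is a limit from the right of visits to $A$. On $G$, the time $\tau$ equals some $S_r$ and is not such a limit. So $X_\tau$ is a point of $A$ which is not regular for $A$. These points form a semipolar set, and it is not essentially polar.
\end{proof}

\section{Proof of Theorem \protect\ref{ex}}

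L\'evy measures carried by a sequence in which each term divides the previous one are a classical source of examples; see Orey \cite{O}. For us their merit is that suitable frequencies do not see the larger jumps.

\begin{lemma}\label{lac}
Let $a_k\downarrow0$, with each $a_{k-1}/a_k$ an integer, and let $\lambda_k>0$, $\rho_k\ge0$. Assume that the following are finite:
\[
b_k=\sum_{l\ge k}\lambda_la_l,\quad z_k=\sum_{l\ge k}(\lambda_l+\rho_l)a_l^2,\quad v_k=\frac{2\pi b_k}{a_{k-1}},\quad\eta_k=\frac{v_{k+1}z_k}{b_k^2}.
\]
Assume also that, for some $0<\beta<\gamma<1$, we have $v_k\ge a_{k-1}^{-\gamma}$ for large $k$ and
\[
\psi(\xi)=\sum_k\lambda_k(1-e^{i\xi a_k})+\sum_k\rho_k(1-\cos\xi a_k)+O(\xi^\beta)\quad\text{as }\xi\to\infty.
\]
If $p>0$ and $\sum\eta_k^p<\infty$, then $\sum\eps_j^p<\infty$.
\end{lemma}

\begin{proof}
For large $j$ let $k$ be the largest index with $4v_k\le2^j$. Choose an integer $n$ with $nv_k/2^j\in[5/4,3/2]$, and put $\xi=2\pi n/a_{k-1}$. The terms of index less than $k$ vanish at $\xi$. Also $\xi b_k=nv_k$ and $\xi^\gamma\le2\pi nv_k$. Hence
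\[
|\psi(\xi)+inv_k|\le\xi^2z_k+C\xi^\beta\le C2^j\Big(\eta_k\frac{2^j}{v_{k+1}}+2^{-j(1-\beta/\gamma)}\Big).
\]
The bracket tends to $0$, since $2^j<4v_{k+1}$. So for large $j$ the point $\xi$ is in the $j$th shell, and $\eps_j$ is at most a constant times the bracket. Finally, the sum of $(2^j/v_{k+1})^p$ over the $j$ attached to a given $k$ is bounded.
\end{proof}

When all the $\rho_k$ vanish we have $z_k\le a_kb_k$, and so
\begin{equation}
\eta_k\le2\pi b_{k+1}/b_k.\label{eta}
\end{equation}

\begin{proof}[Proof of Theorem \ref{ex}]
(i) Here $a_k=(k!)^{-\kappa}$, $\lambda_k=a_k^{-\alpha}$ and $b_k\sim a_k^{1-\alpha}$. By (\ref{eta}), $\eta_k\le Ck^{-\kappa(1-\alpha)}$, so $\sum\sqrt{\eta_k}<\infty$. Since $v_k\sim2\pi a_{k-1}^{-\alpha}k^{-\kappa(1-\alpha)}$, Lemma \ref{lac} applies with any $\gamma<\alpha$. By Theorem \ref{test}, (H) fails for (\ref{main}). It also fails for any exponent which differs from that of (\ref{main}) by $O(\xi^\beta)$ with $\beta<\alpha$.

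If $a_{k+1}\le x<a_k$, then $\Pi((x,\infty))\sim a_k^{-\alpha}$, and $k+1\le\log(1/x)$ for large $k$. This gives the tail bounds. If $1/a_{k-1}<|\xi|\le1/a_k$, then
\[
\re\psi(\xi)\ge\lambda_k\xi^2a_k^2/3\ge c|\xi|^\alpha k^{-2\kappa}\ge c|\xi|^{\alpha/2},
\]
so the transition densities are bounded and smooth.

(ii) Take $\alpha\in(\alpha_1,\alpha_2)$ in (i), and put $\delta=\alpha_2-\alpha$. Choose $\beta<\alpha$ with $\beta>\alpha_1$ and $\beta(1+\delta)>\alpha$. Replace the atom at $a_k$ by a smooth bump of the same mass, supported in $[a_k,a_k+a_k^{1+\delta}]$ and of height at most $Ca_k^{-1-\alpha_2}$. This changes the exponent by at most
\[
\sum_k\lambda_k\min(2,|\xi|a_k^{1+\delta})\le2|\xi|^\beta\sum_ka_k^{\beta(1+\delta)-\alpha}=O(|\xi|^\beta).
\]
Adding $x^{-1-\alpha_1}$ to the L\'evy density makes a further change which is $O(|\xi|^\beta)$.

(iii) Take $a_k=2^{-3^k}$, $\lambda_k=a_k^{-3/4}$ and $\rho_k=1/a_k$ in Lemma \ref{lac}. Let the last term of $\psi$ be $|\xi|^{1/8}$, which makes the densities bounded and smooth. The variation is unbounded because $\sum\rho_ka_k=\infty$. We have
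\[
b_k\sim a_k^{1/4},\qquad z_k\sim a_k,\qquad v_k\sim2\pi a_{k-1}^{-1/4},\qquad\eta_k\sim2\pi a_k^{1/4}.
\]
So the lemma applies with $\beta=1/8$, $\gamma=1/5$ and $p=1/2$.

(iv) Let $\psi^*$ be the exponent of a stable subordinator of index $\beta<\alpha$. We divide the atoms of (\ref{main}) into blocks $k_n\le k<k_{n+1}$, with $k_1=1$. Let $\psi'$ be $\psi^*/2$ plus the contribution of the odd blocks, and $\psi''$ be $\psi^*/2$ plus that of the even blocks. By the proof of (i), (H) fails for $\psi'+\psi''$.

Given $k_n$, choose $j_n$ with $2^{j_n}\ge n(1+2\sum_{k<k_n}\lambda_k)$. Then choose $k_{n+1}>k_n$ so that $|\xi|b_{k_{n+1}}\le1$ on the bounded set $\{\re\psi^*\le2^{j_n+2}\}$. This set contains the $j_n$th shell of both exponents. On it, the exponent which lacks the $n$th block differs from $\psi^*/2$ by at most $2^{j_n}/n$. Since $\re\psi^*=\cos(\pi\beta/2)|\psi^*|$, that exponent has $\eps_{j_n}\ge c$ when $n$ is large. So Theorem \ref{test}(i) applies to both $\psi'$ and $\psi''$.
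\end{proof}

\section{Proof of Theorem \protect\ref{reg}}

\begin{proof}
Suppose that $X$ has bounded variation and drift $b\ne0$. Then points are thin, since $(X_t-X_0)/t\to b$ as $t\downarrow0$. They are not essentially polar, by Kesten's theorem \cite{Ke}. So (H) fails.

For the converse, write the L\'evy--Khintchine formula with the truncation function $\max(-r,\min(x,r))$, and let $B(r)$ be the resulting drift coefficient. Then $B$ is locally absolutely continuous, and
\[
|B'(r)|\le\Pi\{|x|>r\}\le Q(r)\ \text{ a.e.},\qquad|\psi(1/r)+iB(r)/r|\le3Q(r).
\]
Put $D(r)=Q(r)+|B(r)|/r$. Since $Q$ decreases, $D(s)\le2D(r)$ for $r<s$. By (\ref{R}), $|\psi(1/r)|$ is comparable to $D(r)$ for small $r$.

If (H) fails, then $\sum\eps_j<\infty$. Using (\ref{R}) again, we find $r_j\to0$ with
\[
c2^j\le D(r_j)\le C2^j\quad\text{and}\quad\sum\theta_j<\infty,\quad\text{where }\theta_j=r_jQ(r_j)/|B(r_j)|.
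\]
Fix $M>1$. On $[r_j/M,r_j]$ we have $Q\le M^2Q(r_j)$, and hence $|B|\ge|B(r_j)|/2$ once $j$ is large. Therefore
\[
\int_{r_j/M}^{r_j}\frac{Q(r)}{|B(r)|}\,dr\le2M^2\theta_j\quad\text{and}\quad D(r_j/M)\ge cM2^j,
\]
with $c$ independent of $M$. If $M$ is large enough, the second inequality forces $r_{j+1}\ge r_j/M$. So these intervals cover some $(0,r_0]$, and $\int_0^{r_0}Q/|B|<\infty$. It follows that $\log|B(r)|$ has a finite limit as $r\downarrow0$, and then that $\int_0^{r_0}Q<\infty$. This means that $X$ has bounded variation, and its drift is $B(0+)\ne0$.

It remains to check (\ref{R}) in the two stated cases. Always $\re\psi(1/r)\ge V(r)/(3r^2)$. Under regular variation with negative index,
\[
4r^{-2}V(r)\ge\Pi\{r/2<|x|\le r\}\ge c\,\Pi\{|x|>r\},
\]
which gives (\ref{R}).

Now assume (\ref{dens}), and note that $Q(r)=2\int_r^\infty s^{-3}V(s)ds$. For $\delta\in(0,1)$ let $J$ be the set of $x$ such that $|x|/r$ is within $\delta$ of $2\pi n$ for some $n\ge1$. For such $x$ we have $\pi(x)\le Cs^{-3}V(s)$ whenever $2\pi n+1\le s/r\le2\pi n+2$. Summing over $n$ gives $\Pi(J)\le C\delta Q(r)$. Since $\re\psi(1/r)\ge c\delta^2(Q(r)-\Pi(J))$, we obtain (\ref{R}) by taking $\delta$ small. A density which is monotone on each half-line satisfies (\ref{dens}) with $C=3$.
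\end{proof}

\section{Proof of Theorem \protect\ref{sharp}}

At the scale of $a_k$, our subordinator resembles a drift plus a Poisson process. We first prove an inequality for the renewal density of such a process. It expresses the fact that no set can be hit exactly once with probability very close to $1$.

Let $Y$ start at $0$ and be the sum of a drift $b>0$ and a compound Poisson subordinator. For $q\ge0$, its $q$-potential measure has the continuous density
\[
g_q(x)=b^{-1}E\{e^{-qT(x)};Y_{T(x)}=x\},\qquad x\ge0,
\]
where $T(x)=\inf\{t\ge0:Y_t\ge x\}$; see \cite[Chapter III]{B}. We extend $g_q$ to an even function on $\R$. By considering the time of the first extra jump, we see that
\begin{equation}
\text{adding jumps of total rate }\Lambda\text{ changes }g_q\text{ by at most }\Lambda/(qb).\label{couple}
\end{equation}

\begin{lemma}\label{ren}
Let $Y_t=t+N_t$, where $N$ is a Poisson process of rate $m\ge1$. There is an absolute constant $c_1>0$ such that, for every finite positive measure $\mu$ on $\R$,
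\begin{equation}
\iint(2g_0-g_1)(x-y)\,\mu(dx)\mu(dy)\ge\frac{1+c_1m^{-1/2}}{m+1}\,\mu(\R)^2.\label{cop}
\end{equation}
\end{lemma}

\begin{proof}
The kernel is bounded and continuous, so we may take $\mu(dx)=f(x)dx$, with $f\ge0$ continuous, compactly supported and of integral $m+1$. Let $A_t=\int_0^tf(Y_s)ds$ and $u(x)=E_xA_\infty$. Then $u$ is continuous and vanishes for large $x$. By Blackwell's renewal theorem, $u(x)\to1$ as $x\to-\infty$. After a translation we may assume that $f$ is supported in $(0,\infty)$ and that $u\ge3/4$ on $[0,1]$.

Give $Y_0$ the law $(\delta_0(dx)+m\mathbf 1_{(0,1)}(x)dx)/(m+1)$. Taking Laplace transforms shows that the expected occupation measure of $Y$ is then $dx/(m+1)$ on $(0,\infty)$. So $M_t=A_t+u(Y_t)$ is a bounded martingale with mean $1$. Put
\[
R_1=E(A_\infty-1)^2,\qquad R_2=E\iint(1-e^{-|t-s|})\,dA_s\,dA_t.
\]
The double integrals of $g_0(x-y)$ and $(g_0-g_1)(x-y)$ against $\mu\otimes\mu$ are $(m+1)(1+R_1)$ and $(m+1)R_2$ respectively. So we must show that $R_1+R_2\ge c_1m^{-1/2}$, and we may assume $R_1\le1/(48\sqrt m)$.

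Considering the jumps of $M$, we have
\[
R_1\ge\frac m{m+1}\int_0^\infty\{u(x+1)-u(x)\}^2dx.
\]
Hence the set $\Theta$ of $\theta\in(0,1)$ for which $\sum_{n\ge0}\{u(\theta+n+1)-u(\theta+n)\}^2\le4R_1$ has measure at least $1/2$. For $\theta\in\Theta$, the sequence $u(\theta+n)$ must cross from $3/4$ down to $1/4$. By the Cauchy--Schwarz inequality, any such crossing takes at least $1/(16R_1)\ge3\sqrt m$ steps. So there are $L=\lceil\sqrt m\rceil$ consecutive points $\theta+n$ at which $1/4<u<3/4$. Let $J_\theta$ be the first such block, and let $S$ be the time spent by $Y$ in $J=\bigcup_{\theta\in\Theta}J_\theta$. Then
\[
ES\ge\frac L{2(m+1)}\ge\frac1{4\sqrt m}.
\]

We have $S=\int_\Theta S_\theta\,d\theta$, where $S_\theta$ counts the visits to $J_\theta$. The visits of $Y$ to $\theta+\Z$ are one time unit apart. So a visit to $J_\theta$ is followed by another with probability at most $P(1+N_1<\sqrt m)$, which is at most $1/2$ by the one-sided Chebyshev inequality. Thus $ES_\theta^2\le3ES_\theta$, and so $ES^2\le3ES$. Since $12\min(S,1)\ge S-S^2/12$,
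\begin{equation}
E\min(S,1)\ge ES/16\ge1/(64\sqrt m).\label{S}
\end{equation}

Outside an event of probability at most $100R_1$, we have $\sup_t|M_t-1|\le1/10$. In that case, whenever $Y_t\in J$,
\[
A_t=M_t-u(Y_t)\ge3/20\quad\text{and}\quad A_\infty-A_t=M_\infty-M_t+u(Y_t)\ge1/20.
\]
The infimum and supremum of these times are at least $S$ apart. So the double integral in $R_2$ is then at least $c\min(S,1)$. Therefore $E\min(S,1)\le100R_1+CR_2$, and the result follows from (\ref{S}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $\lambda_k=(b_k-b_{k+1})/a_k$, so that $b_k$ has the meaning it had in Lemma \ref{lac}. We require $a_k\le b_{k+1}^2$. Then that lemma applies with $\gamma=1/2$, and (\ref{eta}) gives the last assertion of the theorem. In particular (H) fails when $\sum\sqrt{b_{k+1}/b_k}<\infty$. We have to prove the converse.

Write $m_k=b_k/b_{k+1}-1\ge1$ and $\Lambda_k=\sum_{l\le k}\lambda_l$, and define
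\[
\chi_k(\xi)=-i\xi b_{k+1}+\lambda_k(1-e^{i\xi a_k}),\qquad\psi_k(\xi)=-i\xi b_{k+1}+\sum_{l\le k}\lambda_l(1-e^{i\xi a_l}).
\]
Let $g_q^{(k)}$ and $\tilde g_q^{(k)}$ be the corresponding even potential densities. If $g_q$ refers to Lemma \ref{ren} with $m=m_k$, then by scaling
\begin{equation}
g_q^{(k)}(x)=b_{k+1}^{-1}\,g_{qa_k/b_{k+1}}(x/a_k).\label{scale}
\end{equation}

\emph{Choice of the $a_k$.} Put $q_0=1$. Once $a_1,\dots,a_{k-1}$ are fixed, let
\begin{equation}
q_k=4^k(q_{k-1}+\Lambda_{k-1})/b_{k+1},\qquad e_k(x)=\exp(-q_k|x|/b_k).\label{q}
\end{equation}
We take $a_k$ so small that
\begin{equation}
\sup_x|e_kg_0^{(k)}-g_{q_k}^{(k)}|\le4^{-k}\quad\text{and}\quad\Big\|\frac1{1+\psi_k}-\frac1{1+\psi_{k-1}}\Big\|_{L^2}\le\frac{4^{-k}}{q_k}.\label{choice}
\end{equation}
To see that the first is possible, use (\ref{scale}) and the bound
\[
|e^{-\theta x/(m+1)}g_0(x)-g_\theta(x)|\le E|e^{-\theta x/(m+1)}-e^{-\theta T(x)}|.
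\]
The right side tends to $0$ uniformly in $x\ge0$ as $\theta\downarrow0$, because $T(x)\le x$ and $T(x)/x\to1/(m+1)$ as $x\to\infty$.

For the second, note that $\psi_k\to\psi_{k-1}$ pointwise as $a_k\to0$. The ratio $\chi_k(\xi)/\xi$ is a continuous function of $a_k\xi$ which never vanishes and has a non-zero limit at infinity. So $|\chi_k(\xi)|\ge c|\xi|$, with $c$ independent of $a_k$. As $|\psi_k-\chi_k|\le2\Lambda_{k-1}$, dominated convergence applies.

Since $\psi_k\to\psi$ pointwise, (\ref{choice}) shows that the functions $(1+\psi_k)^{-1}$ are bounded in $L^2$ and that $(1+\psi)^{-1}\in L^2$. So the renewal measure of $X$ has a density. Also
\begin{equation}
\Big\|\frac1{q+\psi}-\frac1{q+\psi_{k-1}}\Big\|_{L^2}\le\frac{2\cdot4^{-k}}{q_k}\quad\text{for all }q\ge1,\label{L2}
\end{equation}
because the left side decreases in $q$.

\emph{Comparison of successive scales.} Suppose that (H) fails, and take $\mu$ from Lemma \ref{energy}. Write $\langle f\rangle=\iint f(x-y)\mu(dx)\mu(dy)$, and put
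\[
w_k=\frac{\langle e_k\rangle}{b_k}=\frac1\pi\int\frac{q_k}{|q_k-i\xi b_k|^2}\,|\hat\mu|^2d\xi.
\]
Replacing $-i\xi b_k$ by $\psi_{k-1}$ changes the integral by at most $C\Lambda_{k-1}/(q_kb_k)\le C4^{-k}$. Replacing $\psi_{k-1}$ by $\psi$ changes it by at most $C4^{-k}$, by (\ref{L2}) and the Cauchy--Schwarz inequality. Thus $\pi w_k-W(q_k)\to0$, and
\begin{equation}
c\le w_k\le C\quad\text{for all large }k.\label{w}
\end{equation}

Now cut $\R$ at the points of a Poisson process of intensity $q_k/b_k$. Two points $x,y$ lie in the same piece with probability $e_k(x-y)$. Apply the scaled form of (\ref{cop}) to the restriction of $\mu$ to each piece, add, and take expectations. Since $q_{k+1}\ge\lambda_k\ge b_{k+1}/a_k$, and $g_q^{(k)}$ decreases in $q$, we get
\begin{equation}
(1+c_1m_k^{-1/2})\,w_k\le\big\langle e_k\,(2g_0^{(k)}-g_{q_{k+1}}^{(k)})\big\rangle.\label{step}
\end{equation}
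By (\ref{couple}) and (\ref{q}), each of the functions
\[
\Big|g_{q_{k+1}}^{(k)}-\frac{e_{k+1}}{b_{k+1}}\Big|,\qquad\frac{(1-e_k)e_{k+1}}{b_{k+1}},\qquad|g_q^{(k)}-\tilde g_q^{(k)}|\quad(q\ge q_k)
\]
is at most $4^{-k}$. Together with the first part of (\ref{choice}), this gives
\[
e_k\,(2g_0^{(k)}-g_{q_{k+1}}^{(k)})\le\frac{e_{k+1}}{b_{k+1}}+2\big(\tilde g_{q_k}^{(k)}-\tilde g_{q_{k+1}}^{(k)}\big)+C4^{-k}.
\]
By Fourier inversion,
\[
\big\langle\tilde g_{q_k}^{(k)}-\tilde g_{q_{k+1}}^{(k)}\big\rangle=\frac1\pi\int\re\frac{q_{k+1}-q_k}{(q_k+\psi_k)(q_{k+1}+\psi_k)}\,|\hat\mu|^2d\xi.
\]
By (\ref{L2}), with $k+1$ in place of $k$, we may replace $\psi_k$ by $\psi$ here at a cost of $C4^{-k}$. So (\ref{step}) becomes
\[
c_1m_k^{-1/2}w_k\le w_{k+1}-w_k+\frac2\pi\{\mathcal E(q_k)-\mathcal E(q_{k+1})\}+C4^{-k}.
\]
The partial sums of the right side are bounded, by (\ref{w}) and Lemma \ref{energy}. The lower bound in (\ref{w}) now gives $\sum m_k^{-1/2}<\infty$. Hence $\sum\sqrt{b_{k+1}/b_k}<\infty$, and the proof is complete.
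\end{proof}

\end{document}
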